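\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\len}{length}
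\DeclareMathOperator{\dlog}{dlog}

\title[The main conjecture at non-split primes]{On the main conjecture for the classical Iwasawa modules of imaginary quadratic fields at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite abelian extension of an imaginary quadratic field $K$, and $\fp$ a prime of $K$ above $p$. Let $F_\infty$ be the compositum of $F$ with all $\Z_p$-extensions of $K$ unramified outside $\fp$, and let $X$ be the Galois group of the maximal abelian $p$-extension of $F_\infty$ unramified outside $\fp$. For split $p$, the main conjecture describes $X$ by a $\fp$-adic $L$-function. We extend it to all inert and ramified $p$, including $p=2$, as an equality of ideals in the integral Iwasawa algebra and with no auxiliary local condition. Here the Iwasawa algebra has two variables, $X$ has positive rank, and the $L$-function lives on a transcendental curve. We show that its largest factor in the Iwasawa algebra is the product of the characteristic ideals of the unramified quotient of $X$ and of the torsion in the inertia subgroup. We also prove that the $\mu$-invariants vanish, and give an analytic criterion for Greenberg's pseudo-nullity conjecture.
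\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field and $\fp$ a prime of $K$ above $p$. When $p$ splits, the main conjecture for the $\Z_p$-extension unramified outside $\fp$ is known over all abelian extensions of $K$. Rubin \cite{Ru} proved it under restrictions on $p$ which exclude $p=2$. Kezuka \cite{Ke} proved it for the Hilbert class field of $\Q(\sqrt{-q})$, with $q\equiv 7\bmod 8$ prime, at every split $p$ prime to the class number, including $p=2$. The general case is due to M\"uller \cite{Mu}, and the equivariant form to Bullach and Hofer \cite{BH}.

When $p$ is inert or ramified, the Iwasawa module is not torsion and the $L$-values are not interpolated by a measure. The main conjectures in the literature are then of two kinds. Some compare class groups with elliptic units and involve no $\fp$-adic $L$-function \cite{Ru,JLK}. Others impose a signed local condition along the cyclotomic or anticyclotomic $\Z_p$-extension \cite{PR,BKO,BKNO}. In this paper we remove the splitting hypothesis from the theorem of \cite{Ke}, keeping both the classical module and the $L$-function.

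Fix embeddings of $\overline\Q$ into $\mathbb C$ and $\Cp$. Let $K_\infty$ be the compositum of the $\Z_p$-extensions of $K$ unramified outside $\fp$. For a finite abelian extension $F/K$, put $F_\infty=FK_\infty$ and write
\[\sG=\Gal(F_\infty/K)=\Delta\times\Gamma,\]
with $\Delta$ finite and $\Gamma\cong\Gal(K_\infty/K)$. Let $X$ be the Galois group of the maximal abelian $p$-extension of $F_\infty$ unramified outside $\fp$, and let $I\subset X$ be generated by the inertia groups. We have an exact sequence
\[0\to I\to X\to A\to 0,\]
in which $A$ is the projective limit of the $p$-class groups. It is well known that $A$ is $\Z_p[[\Gamma]]$-torsion. Let $\cO\subset\Cp$ be the ring of integers of a finite extension of $K_\fp$ containing the values of the characters $\chi$ of $\Delta$. Put $\Lambda=\cO[[\Gamma]]$ and $M^\chi=M\otimes_{\Z_p[\Delta]}\cO(\chi)$. If $p$ splits, $X$ is torsion, and the main conjecture reads
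\[\ch(A^\chi)\ch(I^\chi)=\ch(X^\chi)=\bphi^\chi,\]
where $\bphi^\chi$ is generated by the $\fp$-adic $L$-function with its pole removed.

\emph{From now on, $p$ is inert or ramified in $K$.} Then $\Gamma\cong\Z_p^2$ and $X^\chi$ has rank one. The characters of $\sG$ extending $\chi$ form an open bidisc $\cW$, on which the elements of $\Lambda$ are functions. Those of Hodge--Tate weight zero at the fixed embedding form a curve $\fX\subset\cW$, on which no non-zero element of $\Lambda$ vanishes identically. There is a unique meromorphic function $\nu^\chi$ on $\fX$ interpolating the values $L(\psi,1)$ for Hecke characters $\psi$ of infinity type $\bar\alpha^k$, $k\geq1$ (Proposition \ref{interp}). By the functional equation, these are equivalent to the values at $s=k$ used in \cite{Ke}. Their interpolation at supersingular primes goes back to Katz \cite{Kz}, Boxall \cite{Bo} and Schneider--Teitelbaum \cite{ST}; see also \cite{KS}.

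For an irreducible $f\in\Lambda$ prime to $p$, let $n(f)$ be the largest $n$ such that $\nu^\chi/f^n$ has only finitely many poles on $\fX$. Define
\[\bphi^\chi=\prod_{(f)}(f)^{n(f)}\subset\Lambda.\]
We shall see that this product is finite. It is the largest factor of $\nu^\chi$ in the Iwasawa algebra, and it depends only on the zeros of $\nu^\chi$.

\begin{mainthm}[Main Conjecture for $F_\infty/F$]\label{A}
For every $K$, every non-split $p$, every finite abelian $F/K$ and every character $\chi$ of $\Delta$, we have in $\Lambda$
\[\ch(A^\chi)\,\ch\big((I_\tor)^\chi\big)=\bphi^\chi.\]
\end{mainthm}

Thus a single formula holds at all primes. Its $p$-part is the following analogue of the theorem of Gillard \cite{Gi} and Schneps \cite{Sc}.

\begin{mainthm}\label{B}
The $\Z_p[[\Gamma]]$-modules $A$ and $X_\tor$ have $\mu$-invariant zero.
\end{mainthm}

This vanishing was left open for non-split primes in \cite[Conjecture 5.5]{JLK}. The equivariant results of Bullach and Burns \cite{BB} for $p>3$ use a method which avoids it.

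We can also forbid ramification at only some of the primes above $\fp$. Let $v$ be the prime of $F_\infty$ given by our embedding, and $\sD\subset\sG$ its decomposition group. For $T\subset\sG/\sD$, let $I_T\subset X$ be generated by the inertia groups of the primes $\sigma^{-1}v$, $\sigma\in T$. The functions $\nu^\chi$, multiplied by the augmentation ideal, generate an $\cO[[\sG]]$-module $\cL$ of distributions on $\sG$. Let $\cL_T$ be its image in the space $D_T$ of distributions on the union of the cosets in $T$ (see Section \ref{s:dist}).

\begin{mainthm}\label{C}
The $\Z_p[[\sD]]$-module $X/I_T$ is torsion if and only if $\cL\to\cL_T$ is injective. In that case, we have in $\cO[[\sD]][1/p]$
\[\ch(X/I_T)\,\ch\big((I_T)_\tor\big)=\ch\big((D_T/\cL_T)_\tor\big).\]
If moreover $T$ contains exactly half of the cosets, the second factor on the left is trivial.
\end{mainthm}

We now outline the proofs. In Section \ref{s:L} we obtain $\nu^\chi$ by applying a map $\theta$ from Sen theory to the elliptic units. The global inputs are Kato's reciprocity law \cite{Ka} and the theorem of Johnson-Leung and Kings \cite{JLK}.

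For split $p$ one concludes from the fact that the local units are essentially the Iwasawa algebra. Here $\theta$ sends a module of rank two into a ring of infinite rank over $\Lambda$, and the main step is Theorem \ref{pure}: an element of $\Lambda$ prime to $p$ divides $\theta(c)$ only if it divides $c$. For a divisor arising from a $\Z_p$-extension, this is a vanishing of universal norms, of the kind proved in \cite{CG,Be}. We need it for an arbitrary curve in $\cW$, and prove it by an estimate at the boundary of that curve.

Theorem \ref{B} is proved in Section \ref{s:mu}. We carry Sinnott's method \cite{Si}, in the elliptic form of \cite{Gi,Sc}, over to supersingular reduction.

Greenberg \cite[Conjecture 3.5]{Gr} conjectures that $A$ is pseudo-null, which would give $\bphi^\chi=\Lambda$ for all $F$ and $\chi$. We do not prove this. Corollary \ref{green} shows that it is equivalent to a non-vanishing property of the one-variable functions $\nu^\chi$. The corresponding criterion for split $p$ uses a pair of two-variable $L$-functions \cite{BCG}. The ideal in Theorem \ref{C}, on the other hand, can be non-trivial, as we show at the end of the paper.

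\section{Construction of the $\fp$-adic $L$-functions}\label{s:L}

Put $\Phi=K_\fp$. Let $\varpi$ be a uniformiser of $\cO$ and $\Bbbk$ its residue field. We write $\eps$ for the cyclotomic character and $G_\Psi$ for the absolute Galois group of a field $\Psi$.

\subsection{The Map $\theta$}\label{s:theta}

Let $\Psi\subset\Cp$ be finite over $\Phi$. By Tate \cite[\S3]{Ta}, the $\Psi$-vector space $H^1(G_\Psi,\Cp)$ has dimension one, and is spanned by any ramified continuous homomorphism $G_\Psi\to\Q_p$. So every $\ell\colon G_\Psi\to\Q_p$ has class $w(\ell)\log\eps$ with $w(\ell)\in\Psi$, and $w(\ell)\ne0$ if $\ell$ is ramified.

Let $R$ be an affinoid $\Psi$-algebra and $\rho\colon G_\Psi\to R^\times$ a continuous character. Writing $\log\rho=\sum r_i\ell_i$, we call $a=\sum r_iw(\ell_i)\in R$ the \emph{weight} of $\rho$. Put $h^i(R)=H^i(G_\Psi,R\hat\otimes_\Psi\Cp)$, where $g$ acts by $b\mapsto\rho(g)g(b)$. The next lemma is a case of Sen theory in families \cite{Se}.

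\begin{lem}\label{sen}
The map $h^1(R)\to h^1(R/a)$ is bijective. If $a$ is not a zero-divisor, then $h^0(R)=0$. If $a=0$, then cup product with $\log\eps$ is a bijection $h^0(R)\to h^1(R)$.
\end{lem}

\begin{proof}
We may replace $G_\Psi$ by an open normal subgroup $G_{\Psi'}$ and take invariants afterwards. We have $\log\rho(g)=a\log\eps(g)+g(\beta)-\beta$ with $\beta\in R\otimes\Cp$. Subtracting an element of $R\otimes\overline\Phi$ and enlarging $\Psi'$, we may assume that all terms are small. Multiplication by $\exp\beta$ then reduces us to $\rho=\eps^a$.

Let $\Psi'_n$ be the layers of the cyclotomic $\Z_p$-extension $\Psi'_\infty/\Psi'$, and let $\tau_n$ generate $\Gal(\Psi'_\infty/\Psi'_n)$. By \cite[\S3]{Ta}, we may replace $\Cp$ by the completion of $\Psi'_\infty$. This completion is $\Psi'_n\oplus Z_n$, where $(\tau_n-1)^{-1}$ exists on $Z_n$ and is bounded independently of $n$. Hence $\eps^a(\tau_n)\tau_n-1$ is invertible on $R\hat\otimes Z_n$ for large $n$. The cohomology of $G_{\Psi'_n}$ is therefore the kernel and cokernel of $\eps^a(\tau_n)-1$ on $R\otimes\Psi'_n$. This element is $a$ times a unit, and the lemma follows.
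\end{proof}

Now let $\rho\colon G_\Phi\to\Lambda^\times$ be the product of a character of finite order and a homomorphism $G_\Phi\to\Gamma$ under which inertia has open image. Write the latter as $\gamma_1^{\ell_1}\gamma_2^{\ell_2}$ for a basis $\gamma_1,\gamma_2$ of $\Gamma$. The weight of $\rho$ is the function
\begin{equation}\label{weight}
a=w_1\log\gamma_1+w_2\log\gamma_2,\qquad w_i=w(\ell_i)\in\Phi,
\end{equation}
on the bidisc $\cW$ attached to $\Lambda$. Every non-zero $\Q_p$-linear combination of $\ell_1,\ell_2$ is ramified, so $w_1,w_2$ are linearly independent over $\Q_p$.

Let $\fX$ be the smooth curve $a=0$. Embed $\Gamma$ in $\Phi$ by $\gamma_1\mapsto w_2$, $\gamma_2\mapsto-w_1$. Then $\fX$ is the variety of locally $\Phi$-analytic characters of $\Gamma$. It is the image of the corresponding variety for an $\cO_\Phi$-lattice containing $\Gamma$, which over $\Cp$ is an open disc \cite[Theorem 3.6]{ST}. So the ring $D$ of holomorphic functions on $\fX$ over $\Cp$ is a domain. It contains $\Lambda$, because $\fX$ contains all characters of finite order.

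Applying Lemma \ref{sen} on the affinoids of $\fX$, we obtain a $\Lambda$-linear map
\[\theta\colon H^1(G_\Phi,\Lambda(\rho))\to D.\]
It is characterised by the identity $c=\theta(c)\log\eps$ in the groups $h^1$.

\subsection{Elliptic Units}\label{s:units}

We follow \cite[\S15]{Ka}. Let $\mathfrak m$ be an ideal such that $\cO_K^\times\to(\cO_K/\mathfrak m)^\times$ is injective. A \emph{CM pair} of modulus $\mathfrak m$ is an elliptic curve $E$ with normalised complex multiplication by $\cO_K$, together with a point $\alpha$ of exact order $\mathfrak m$. Such pairs are defined over the ray class field $K(\mathfrak m)$, and $\Gal(K(\mathfrak m)/K)$ permutes their isomorphism classes simply transitively. For $\fa\ne\cO_K$ prime to $6p\mathfrak m$, there is a canonical function $\Theta_{E,\fa}$ with divisor $\mathrm N\fa\,(0)-E[\fa]$, compatible with base change. The elliptic units are the values $\Theta_{E,\fa}(\alpha)^{-1}$.

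Fix $\chi$, and let $\rho\colon G_K\to\sG\to\Lambda^\times$ be given by $\delta\gamma\mapsto\chi(\delta)\gamma$. Its restriction to $G_\Phi$ is as in Section \ref{s:theta}. Let $\ff$ be the prime-to-$p$ conductor of $\rho$, let $S$ be the set of primes dividing $p\ff$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. The ideal $J\subset\Lambda$ generated by all $\rho(g)-1$ lies in no prime of height one.

The elliptic units of modulus $\ff p^n$ are norm compatible. By Kummer theory and twisting, they give a class $z_\fa\in H^1(G_S,\Lambda(\rho))$. The quotient
\[z=z_\fa\big/\big(\mathrm N\fa\,(1-\rho(\sigma_\fa)^{-1})\big),\]
where $\sigma_\fa$ is the Artin symbol, is independent of $\fa$. Thus $Jz\subset H^1(G_S,\Lambda(\rho))$. The following is \cite[Theorem 5.2]{JLK}, transported by an automorphism of $\Lambda$.

\begin{thm}[Johnson-Leung--Kings]\label{jlk}
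The module $H^1(G_S,\Lambda(\rho))$ has rank one, and $H^2(G_S,\Lambda(\rho))$ is torsion. For every prime $P\subset\Lambda$ of height one,
\[\len\big(H^1(G_S,\Lambda(\rho))_P/\Lambda_Pz\big)=\len H^2(G_S,\Lambda(\rho))_P.\]
\end{thm}

Let $G$ be $G_S$ or $G_\Phi$, and put $Y(G)=H_1(G,\Lambda(\rho^{-1}))$. If $\rho$ factors through an abelian quotient $G/G'$, the homology of $G/G'$ is killed by all $\rho(g)-1$, and so vanishes at $P$. Hence $Y(G)_P=(G'^{\,\mathrm{ab}}\otimes_{G/G'}\Lambda)_P$. The universal coefficient theorem over the discrete valuation ring $\Lambda_P$ gives
\begin{equation}\label{uct}
\begin{aligned}
H^1(G,\Lambda(\rho))_P&=\Hom(Y(G)_P,\Lambda_P),\\
\len\big(H^2(G,\Lambda(\rho))_P\big)_\tor&=\len\,(Y(G)_P)_\tor.
\end{aligned}
\end{equation}

\begin{lem}\label{classical}
If $p\notin P$, then $Y(G_S)_P=X^\chi_P$. The module $Y(G_\Phi)_P$ is free of rank two, and its image in $X^\chi_P$ is $I^\chi_P$.
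\end{lem}

\begin{proof}
After inverting $p$, the $\chi$-parts are unchanged when $F$ is enlarged, so we may compute with $F_\infty=K(\ff p^\infty)$. For $\fl\mid\ff$, the inertia group of $\fl$ in $\sG$ acts trivially on the inertia groups above $\fl$ in an abelian $p$-extension of $F_\infty$. It acts non-trivially through $\chi$, so these groups vanish at $P$. This proves the first assertion.

Modulo $P$, the restriction of $\rho$ to $G_\Phi$ is neither $1$ nor $\eps$. Local duality and the Euler characteristic formula therefore show that $Y(G_\Phi)_P$ is free of rank two. Finally, $\sD$ acts trivially on the unramified quotient of the local Galois group, so this quotient vanishes at $P$.
\end{proof}

\subsection{The $\fp$-adic $L$-function}\label{s:dist}

Define $\nu^\chi=\theta(z|_{G_\Phi})$. It is holomorphic on $\fX$, except possibly at the trivial character.

Let $\psi$ be a Hecke character with $\psi((\alpha))=\bar\alpha^k$ for $\alpha\equiv1$ modulo its conductor, where $k\geq1$. The Galois character $\rho_\psi\colon\sigma_\fa\mapsto\psi(\fa)$ has weight zero. Write $L_\fp(\psi,s)$ for the complex $L$-function with the Euler factor at $\fp$ removed.

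\begin{prop}\label{interp}
There are periods $\Omega_\infty\in\mathbb C^\times$ and $\Omega_\fp\in\Cp^\times$ such that, whenever $\rho_\psi\in\fX$,
\[\Omega_\fp^{-k}\,\nu^\chi(\rho_\psi)=(2\pi i)^{k-1}\,\Omega_\infty^{-k}\,L_\fp(\psi,1).\]
These values determine $\nu^\chi$.
\end{prop}

\begin{proof}
Let $\Omega_\infty$ and $\Omega_\fp$ be the complex and Hodge--Tate periods of an algebraic differential $\omega$ on a CM curve, with the conventions of \cite[\S15]{Ka}. By \cite[(15.16.1)]{Ka}, the specialisation of $z$ at $\rho_\psi$ is the $k$-th twist of the zeta element of the newform of weight $k+1$ attached to $\bar\psi$. By \cite[Theorem 12.5(1)]{Ka} with $r=1$, its dual exponential is $(2\pi i)^{k-1}\Omega_\infty^{-k}L_\fp(\psi,1)\,\omega^{\otimes k}$. The dual exponential is defined by $c=\exp^*(c)\log\eps$ over $B_{\mathrm{dR}}^+$, and reduction to $\Cp$ gives the formula.

As $k\to0$ $p$-adically, the points $\rho_\psi$ accumulate at the characters of finite order. Uniqueness follows since $\fX$ is connected.
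\end{proof}

We can now make the notation of Theorem \ref{C} precise. Let $D(\sG)$ be the product over $\chi$ of the rings $D$, and define $D(\sD)$ in the same way from $G_\Phi\to\sD$. By \cite{ST}, these are algebras of locally analytic distributions. The curve for $\sG$ is the inverse image of the curve for $\sD$, so
\[D(\sG)=\cO[[\sG]]\otimes_{\cO[[\sD]]}D(\sD)=\bigoplus_{\sigma\in\sG/\sD}\sigma D(\sD).\]
Let $D_T$ be the sum of the terms with $\sigma\in T$. Put $\cL=\prod_\chi J\nu^\chi\subset D(\sG)$, and let $\cL_T$ be its projection to $D_T$. The characteristic ideal of $(D_T/\cL_T)_\tor$ is defined by its lengths at the height one primes not containing $p$.

\section{Divisibility by Elements of the Iwasawa Algebra}

This section is local, and $\rho$ is any character as in Section \ref{s:theta}. Fix an irreducible $f\in\Lambda$ prime to $p$, and put $P=(f)$.

\subsection{The Boundary of a Curve}

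Let $\Psi\subset\Cp$ be finite over $\cO[1/p]$, with residue field $\Bbbk'$. Let $\cO_\Psi^\dagger$ be the ring of series $\sum_{m\in\Z}b_mx^m$ with $b_m\in\cO_\Psi$ which converge on some annulus $r_0\leq|x|<1$. It is a henselian discrete valuation ring with residue field $\Bbbk'((x))$ \cite[\S2]{Ma}. Put $|\sum b_mx^m|_r=\sup|b_m|r^m$.

If $u\in\cO_\Psi^\dagger$ reduces to an element of $x\Bbbk'[[x]]$, then $|u|_r<1$ for $r$ close to $1$. We may therefore substitute $u$ into power series over $\cO$.

\begin{lem}\label{end}
For some $\Psi$, there are $u_1,u_2\in\cO_\Psi^\dagger$ whose reductions lie in $1+x\Bbbk'[[x]]$ and are not both $1$, such that the substitution $j\colon\Lambda\to\cO_\Psi^\dagger$, $\gamma_i\mapsto u_i$, has kernel $P$.
\end{lem}

\begin{proof}
By Weierstrass preparation, we may write $\Lambda=\cO[[t_1,t_2]]$ and assume that $f$ is a distinguished polynomial in $t_2$. Localise the normalisation of $\Lambda/P$ at a height one prime above $\varpi$. This gives a discrete valuation ring whose residue field is finite over $\Bbbk((t_1))$.

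Epp's theorem \cite{Ep} says that, after a finite extension $\Psi$ of the constants, a uniformiser of $\cO_\Psi$ becomes a uniformiser of this ring. After a further unramified extension, its residue field is $\Bbbk'((x))$. By Cohen's theorem, its completion is then $\cO_\Psi$-isomorphic to that of $\cO_\Psi^\dagger$.

Let $\tau_1,\tau_2$ be the images of $t_1,t_2$. Their reductions lie in $x\Bbbk'[[x]]$, and that of $\tau_1$ is non-zero. On $\cO[[t_1]]$, our map is the substitution of $\tau_1$, since the two maps agree residually and on the $p$-basis $t_1$. So $f(\tau_1,\tau_2)=0$, while $\partial f/\partial t_2$ does not vanish at $(\tau_1,\tau_2)$.

Approximate the $\tau_i$ $p$-adically by elements of $\cO_\Psi^\dagger$, and apply Hensel's lemma in the second variable. This gives a zero of $f$ in $\cO_\Psi^\dagger$ with the same reduction. The resulting map is injective on $\cO[[t_1]]$, over which $\Lambda/P$ is finite, so its kernel is $P$.
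\end{proof}

Thus $j$ defines a morphism from an annulus $r_0\leq|x|<1$ to the curve $f=0$ in $\cW$. Write $j(a)$ for the pull-back of the weight \eqref{weight}.

\begin{lem}\label{unbounded}
We have $|j(a)|_r\to\infty$ as $r\to1$.
\end{lem}

\begin{proof}
Let $\phi$ be the Frobenius of $W(\Bbbk')$. By the theory of the Artin--Hasse exponential, $u_s$ has the same reduction as a series
\[\tilde u_s=\exp\Big(\sum_{p\nmid m}\sum_{i\geq0}\phi^i(y_{s,m})\frac{x^{mp^i}}{p^i}\Big)\in1+xW(\Bbbk')[[x]],\qquad y_{s,m}\in W(\Bbbk').\]
Since $|u_s/\tilde u_s-1|_1<1$, the series $\log(u_s/\tilde u_s)$ has bounded coefficients. So the coefficient of $x^{mp^i}$ in $j(a)$ is
\[p^{-i}\big(w_1\phi^i(y_{1,m})+w_2\phi^i(y_{2,m})\big)+O(1).\]
The bracket is periodic in $i$. If $j(a)$ were bounded, it would vanish for all $i$ and $m$. Choosing $m$ with $(y_{1,m},y_{2,m})\ne(0,0)$, we would find that $w_1/w_2$ lies in $W(\Bbbk')[1/p]$ and is fixed by $\phi$. This contradicts the independence of $w_1,w_2$ over $\Q_p$.
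\end{proof}

\begin{cor}\label{meet}
The function $f$ has infinitely many zeros on $\fX$, and all but finitely many of them are simple.
\end{cor}

\begin{proof}
Being unbounded, $j(a)$ has zeros with $|x|\to1$. Their images leave every affinoid of $\cW$, which gives the first assertion.

The vector field $\partial=w_2\gamma_1\,\partial/\partial\gamma_1-w_1\gamma_2\,\partial/\partial\gamma_2$ preserves $\Lambda[1/p]$, vanishes nowhere and kills $a$. If $f$ divided $\partial f$, then $\partial$ would be tangent to the curve $f=0$, and $j(a)$ would be constant. So $f$ and $\partial f$ have only finitely many common zeros.
\end{proof}

\subsection{The Divisibility Theorem}

Put $H=H^1(G_\Phi,\Lambda(\rho))$.

\begin{thm}\label{pure}
For $c\in H$ and $n\geq0$, the following are equivalent:
\begin{enumerate}
\item[(i)] $c\in f^nH_P$;
\item[(ii)] $\theta(c)/f^n$ has only finitely many poles on $\fX$;
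\item[(iii)] $\theta(c)\in f^nD_P$.
\end{enumerate}
In particular, $\theta\colon H_P\to D_P$ is injective with torsion-free cokernel.
\end{thm}

\begin{proof}
Assume (i). The image of $c$ in $H^1(G_\Phi,\Lambda/f^n)$ is killed by some $s\notin P$, so it comes from $H^0(G_\Phi,\Lambda/(f^n,s))$. Hence $(\rho(g)-1)c\in f^nH$ for all $g\in G_\Phi$. The functions $\rho(g)-1$ have finitely many common zeros, and (ii) follows.

If (ii) holds, the poles are defined over $\overline\Phi$, so they can be cancelled by an element of $\Lambda$ outside $P$. This gives (iii).

It remains to deduce (i) from (iii). As $D$ is torsion-free, induction reduces us to $n=1$. Multiplying $c$ by an element outside $P$, we may assume that $\theta(c)\in fD$.

Take $\Psi$ and $j$ from Lemma \ref{end}, put $G=G_\Psi$, and write $\rho_j=j\circ\rho$. Inertia has open image in $\Gamma$, and $1+x\Bbbk'[[x]]$ is torsion-free. So there is $g_0$ in the inertia subgroup of $G$ such that the reduction of $\rho_j(g_0)$ is not $1$. Represent $c$ by a cocycle $(c_g)$, and put
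\[e_g=j\big((\rho(g_0)-1)c_g-(\rho(g)-1)c_{g_0}\big)\qquad(g\in G).\]
This is a cocycle with $e_{g_0}=0$.

It suffices to show that $e=0$. Indeed, $(\rho(g_0)-1)c$ then vanishes in $H^1(G,\Lambda/P)$. Corestriction gives $[\Psi:\Phi](\rho(g_0)-1)c\in fH$, and the factor in front of $c$ is not in $P$.

Suppose that $e\ne0$, and scale it by an element of $\Psi$ so that $\max_g|e_g|_1=1$. The $e_g$ are $j(\Lambda)$-linear combinations of finitely many among them, and $|j(\lambda)|_r\leq1$ for all $\lambda\in\Lambda$. Hence
\begin{equation}\label{norme}
\lim_{r\to1}\ \sup_g|e_g|_r=1.
\end{equation}

\emph{Step 1: $e$ is a coboundary over $\Cp$.} Let $R$ be the affinoid algebra of an annulus $r_0\leq|x|\leq r_1$, with $r_1<1$. The subscheme $j(a)=0$ maps to $\fX$, and $f$ vanishes on it. As $\theta(c)\in fD$, the class of $e$ in $h^1(R/j(a))$ is zero. By Lemma \ref{sen}, $e$ is the coboundary of a unique element of $R\hat\otimes\Cp$. Letting $r_1\to1$, we obtain a series $b=\sum b_mx^m$ over $\Cp$, convergent on $r_0\leq|x|<1$, such that
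\begin{equation}\label{cob}
e_g=\rho_j(g)\,g(b)-b\qquad(g\in G).
\end{equation}

\emph{Step 2: $|b_m|\leq1$ for all $m$.} Take $r\in(r_0,1)$ outside $|\Cp^\times|$, and let $\mathcal K_r$ be the completion of $\Cp[x,x^{-1}]$ for $|\cdot|_r$. Each non-zero element has a single dominant term, so it has the form $\beta x^m(1+h)$ with $|h|_r<1$. Thus $\mathcal K_r$ is a field. Sending this element to $\log_p\beta+\log(1+h)$ defines a $G$-equivariant homomorphism $\log\colon\mathcal K_r^\times\to\mathcal K_r$. By \eqref{cob},
\[\log(1+e_g/b)=\log\rho_j(g)+g(\log b)-\log b.\]
So the left-hand side is a cocycle cohomologous to $j(a)\log\eps$.

By the open mapping theorem, there is a constant $B$ with the following property: every continuous cocycle $y\colon G\to\Cp$ of class $\lambda\log\eps$, $\lambda\in\Psi$, satisfies $|\lambda|\leq B\sup_g|y_g|$. Applying this to each coefficient gives
\[|j(a)|_r\leq B\,\sup_g|\log(1+e_g/b)|_r.\]
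Suppose that some $|b_m|>1$. By \eqref{norme}, there is $\kappa<1$ such that $|e_g/b|_r\leq\kappa$ for all $g$ and all $r$ close to $1$. Then $|j(a)|_r\leq B\max_{i\geq1}\kappa^i/|i|$ for these $r$, contrary to Lemma \ref{unbounded}.

\emph{Step 3: reduction.} We may now reduce \eqref{cob} modulo the maximal ideal of $\cO_{\Cp}$, and obtain an identity in the field $\overline{\mathbb F}_p((x))$. The element $g_0$ acts trivially on this field, and $e_{g_0}=0$. So $(\bar\rho_j(g_0)-1)\bar b=0$, and hence $\bar b=0$. But then $\bar e_g=0$ for all $g$, contrary to our scaling. This proves (i).

The last assertion follows because $H_P$ is free of finite rank, by \eqref{uct}.
\end{proof}

\section{Proof of the Main Conjecture for $F_\infty/F$}

\subsection{The $\mu$-invariants}\label{s:mu}

We begin with a supersingular form of the independence lemma of \cite{Si,Gi,Sc}.

\begin{lem}\label{indep}
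Let $\bar E$ be an elliptic curve over $\overline{\mathbb F}_p$ with an action of $\cO_K$, and let $\eta_1,\dots,\eta_s\in\cO_\Phi^\times$ be distinct modulo $K^\times$. Let $\omega_i$ be rational differentials on $\bar E$, regular at the origin, such that $\sum[\eta_i]^*\omega_i=0$ on the formal group. Then no $\omega_i$ has a pole.
\end{lem}

\begin{proof}
Each $[\eta_i]$ multiplies the invariant differential by a non-zero constant. So we must show that a relation $\sum r_i\circ[\eta_i]=0$ between rational functions forces each $r_i$ to be constant.

The Zariski closure of the image of $([\eta_1],\dots,[\eta_s])$ in $\bar E^s$ is irreducible and closed under addition, so it is an abelian variety $V$. The projections $\pi_i\colon V\to\bar E$ are surjective, and $\sum r_i\circ\pi_i=0$. The poles of $r_i\circ\pi_i$ are translates of the reduced identity component of $\ker\pi_i$.

If $r_i$ is not constant, its poles must cancel, so this component is the same for some $l\ne i$. Then $\beta\pi_i=\beta'\pi_l$ for some isogenies $\beta,\beta'$ of $\bar E$, and $\eta_i/\eta_l$ lies in the quaternion algebra $\End(\bar E)\otimes\Q$. It commutes with $K$ and so belongs to $K$, a contradiction.
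\end{proof}

\begin{prop}\label{mu}
For every $F$ and $\chi$, we have $H^2(G_S,\Lambda(\rho))_{(\varpi)}=0$.
\end{prop}

\begin{proof}
Suppose not. Choose a multiple $\fg$ of $\ff$, prime to $p$, such that $\cO_K^\times\to(\cO_K/\fg)^\times$ is injective, and take $\fa$ prime to $6p\fg$. By Theorem \ref{jlk}, the image of $z_\fa$ in $H^1(G_S,\Lambda/\varpi)$ is killed by some non-zero $s\in\Bbbk[[\Gamma]]$. Since $\Bbbk[[\Gamma]]/s$ has no non-zero finite submodule, it has no Galois invariants. So the image of $z_\fa$ is zero. By the norm relations, the same holds for the class made from the units of modulus $\fg\fp^n$.

Let $\Delta'=\Gal(K(\fg p^\infty)/K_\infty)$. Let $(E,\alpha)$ be a CM pair of modulus $\fg$, let $Q_n\in E$ have exact order $\fp^n$, and put $\xi_n=\Theta_{E,\fa}(\alpha+Q_n)$. At level $n$, our class is the corestriction along $\Delta'$ of a twist of a conjugate of $\xi_n^{-1}$. Restricting it back, we find a character $\bar\chi\colon\Delta'\to\Bbbk^\times$ such that, for all large $n$,
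\begin{equation}\label{rel}
\sum_{\delta\in\Delta'}\delta(\xi_n)\otimes\bar\chi(\delta)=0\quad\text{in }K(\fg\fp^n)^\times\otimes\Bbbk.
\end{equation}

Inertia above $\fp$ acts on the prime-to-$p$ torsion of $E$ through $\cO_K^\times$ and fixes $\alpha$. So $E$ and its conjugates have good reduction there. Let $\mathscr I$ be the ring of integers of the completed maximal unramified extension of $\Phi$. Over $\mathscr I$, the formal group of $E$ is a Lubin--Tate group for $\Phi$; let $t$ be a parameter on it.

For each $\delta$, choose an $\cO_K$-isogeny $\lambda_\delta\colon E\to E^\delta$ over $K(\fg)$ of degree prime to $p$ \cite[II.1.5]{dS}. There is $\eta_\delta\in\cO_\Phi^\times$ such that $\delta(Q)=\lambda_\delta(\eta_\delta Q)$ for all $Q\in E[p^\infty]$. Thus
\[\delta(\xi_n)=r_\delta(\eta_\delta Q_n),\qquad r_\delta(Q)=\Theta_{E^\delta,\fa}(\alpha^\delta+\lambda_\delta Q).\]
Here $r_\delta$ is a rational function whose expansion is a unit of $\mathscr I[[t]]$.

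The units $\delta(\xi_n)$ lie in the valuation ring $\mathscr I[t(Q_n)]$. Its reduction modulo $\fp$ is $\overline{\mathbb F}_p[t]/t^{N_n}$, with $N_n\to\infty$. The logarithmic derivative is defined on the units of this ring, with values modulo $t^{N_n-1}$, and it kills $p$-th powers. Applying it to \eqref{rel} and letting $n\to\infty$ gives
\begin{equation}\label{forms}
\sum_{\delta\in\Delta'}\bar\chi(\delta)\,[\eta_\delta]^*\dlog\bar r_\delta=0.
\end{equation}

Let $\Delta_1$ be the set of $\delta$ with $\eta_\delta\in K$. For such $\delta$, the action on the Tate module is induced by a quasi-isogeny $\lambda\colon E\to E^\delta$. If $\delta^N=1$, the composite $\lambda^{\delta^{N-1}}\circ\dots\circ\lambda$ acts trivially on the Tate module, so it is the identity. The fractional ideal of $K$ attached to $\lambda$ therefore has trivial $N$-th power, and $\lambda$ is an isomorphism.

For $\delta\in\Delta_1$ we may thus take $\lambda_\delta=\lambda$ and $\eta_\delta=1$. Then $r_\delta(Q)=\Theta_{E,\fa}(\alpha_\delta+Q)$, where $\alpha_\delta=\lambda^{-1}\alpha^\delta\in E[\fg]$. The points $\alpha_\delta$ are distinct, because $(E,\alpha+Q_n)^\delta\cong(E,\alpha_\delta+Q_n)$ for all $n$.

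Group the terms of \eqref{forms} by the class of $\eta_\delta$ modulo $K^\times$. Within a class, all $\eta_\delta$ are $\cO_K$-multiples of a single unit $\eta$, so their contribution is $[\eta]^*$ of a rational differential. By Lemma \ref{indep}, the differential
\[\sum_{\delta\in\Delta_1}\bar\chi(\delta)\dlog\overline\Theta_{E,\fa}(\alpha_\delta+Q)\]
has no pole. But reduction is injective on $E[\fa\fg]$, so the sets $-\alpha_\delta+E[\fa]$ remain disjoint. The residue at $-\alpha+Q_0$, for $0\ne Q_0\in E[\fa]$, is therefore $-1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Enlarge $S$ to contain all primes ramified in $F_\infty$. No prime splits completely in $K_\infty$, so the local cohomology groups at primes away from $p$ vanish at $(\varpi)$. Hence Proposition \ref{mu} remains true for this $S$.

Modulo $\varpi$, the Galois modules $\cO[[\sG]]$ and $\cO[[\sG]](1)$ are successive extensions of modules of the form $(\Lambda/\varpi)(\rho)$, for characters belonging to $F(\mu_p)$. As $G_S$ has cohomological $p$-dimension at most two, the group $H^2$ of each vanishes at $(\varpi)$.

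For the first module, the argument of \eqref{uct} shows that the $S$-ramified Iwasawa module has no torsion at $(\varpi)$. For the second, $H^2$ contains the limit of the $S$-class groups. These two modules differ from $X$ and $A$ by modules generated by tame inertia groups and by Frobenius elements of primes in $S$. The latter have $\mu=0$, again because no prime splits completely.
\end{proof}

\subsection{The Characteristic Ideals}

\begin{lem}\label{alg}
Let $R$ be a discrete valuation ring, and $Y\to M$ a map of finitely generated $R$-modules with image $N$. Let $Z\subset\Hom(M,R)$ have colength $\len M_\tor$. Then $Z\to\Hom(Y,R)$ is injective if and only if $M/N$ is torsion. In that case, the torsion submodule of its cokernel has length $\len(M/N)+\len N_\tor$.
\end{lem}

\begin{proof}
The first assertion is clear over the fraction field. A matrix and its transpose have the same elementary divisors. So the torsion in the cokernel of $\Hom(M,R)\to\Hom(Y,R)$ has the same length as $M/(N+M_\tor)$. Passing to $Z$ adds $\len M_\tor$. Now use the exact sequence
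\[0\to N_\tor\to M_\tor\to M/N\to M/(N+M_\tor)\to0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{B}, both sides are prime to $p$. Let $P=(f)$ be a height one prime not containing $p$. By Theorem \ref{jlk}, \eqref{uct} and Lemma \ref{classical}, we may apply Lemma \ref{alg} with
\[R=\Lambda_P,\qquad M=X^\chi_P,\qquad Y=Y(G_\Phi)_P,\qquad Z=Rz.\]
Here $N=I^\chi_P$, the module $M/N=A^\chi_P$ is torsion, and $\Hom(Y,R)=H_P$. Hence $\len A^\chi_P+\len(I^\chi_P)_\tor$ is the largest $n$ with $z|_{G_\Phi}\in f^nH_P$. By Theorem \ref{pure}, applied to $sz$ for $s$ in a finite generating set of $J$, this integer is $n(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $R$ be the localisation of $\cO[[\sD]]$ at a height one prime $P$ not containing $p$. Put $R'=R\otimes_{\cO[[\sD]]}\cO[[\sG]]$ and $M=X\otimes R$. Taking the coefficient of the trivial coset identifies $\Hom_{R'}(M,R')$ with $\Hom_R(M,R)$. Let $Z$ be the $R'$-submodule generated by the classes $z$ for all $\chi$. Applying Theorem \ref{jlk}, \eqref{uct} and Lemma \ref{classical} at the primes above $P$, we see that $Z$ has colength $\len M_\tor$.

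Let $Y$ be the sum of the local modules of Lemma \ref{classical}, formed over $R$, at the primes $\sigma^{-1}v$ with $\sigma\in T$. Its image in $M$ is $I_T\otimes R$. The map $Z\to\Hom(Y,R)$ is restriction to $G_\Phi$, followed by projection to the terms indexed by $T$ in
\[H^1(G_\Phi,\cO[[\sG]])=\bigoplus_{\sigma\in\sG/\sD}\sigma H^1(G_\Phi,\cO[[\sD]]).\]
The map $\theta$ respects this decomposition. Apply Theorem \ref{pure}, with $\sD$ in place of $\sG$, to each term. It shows that $\theta$ embeds $\Hom(Y,R)$ in $(D_T)_P$ with torsion-free cokernel. Moreover, $\theta$ carries the image of $Z$ onto $(\cL_T)_P$.

Taking $T=\sG/\sD$ shows that $Z\cong\cL_P$, since $A$ is torsion. The first two assertions now follow from Lemma \ref{alg}.

Finally, $M$ has rank $[\sG:\sD]$ and $Y$ is free of rank $2\#T$. If these ranks agree and $X/I_T$ is torsion, then $Y\to M$ is injective, so $I_T\otimes R$ is free.
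\end{proof}

\begin{cor}\label{green}
Suppose that $\boldsymbol\mu_{2p}\subset F$. Then $A$ is pseudo-null if and only if, for every $\chi$ and every irreducible $f\in\Lambda$ prime to $p$, the function $\nu^\chi$ is non-zero at infinitely many zeros of $f$ on $\fX$.
\end{cor}

\begin{proof}
By Corollary \ref{meet}, the condition says that $\bphi^\chi=\Lambda$ for all $\chi$. It implies that $A$ is pseudo-null, by Theorems \ref{A} and \ref{B}.

Conversely, suppose that $A$ is pseudo-null, and let $P$ have height one with $p\notin P$. The local groups $H^2$ at the primes dividing $p\ff$ vanish at $P$. As $\boldsymbol\mu_{p^\infty}\subset F_\infty$, Kummer theory shows that $H^2(G_S,\Lambda(\rho))_P$ is a quotient of a localised twist of $A$, and so is zero. By \eqref{uct} and Lemma \ref{classical}, $X^\chi_P$ is torsion-free. Hence $\bphi^\chi=\Lambda$ by Theorem \ref{A}.
\end{proof}

We end with an example of Theorem \ref{C}. Let $F=KK'$, where $K'$ is an imaginary quadratic field in which $p$ splits as $\mathfrak{qq}^*$. Let $T$ correspond to the primes above $\mathfrak q^*$, which are half of those above $\fp$.

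Then $X/I_T$ is torsion. Otherwise, for every ramified character $\eta$ of finite order of the cyclotomic $\Z_p$-extension of $F$, there would be a non-zero class in $H^1(F,\eta)$ unramified outside $\mathfrak q$. This contradicts the $\mathfrak q$-adic Leopoldt conjecture for abelian extensions of $K'$, which holds by Brumer's theorem \cite{Br}.

Suppose in addition that $p\geq5$ divides the class number of $K$. The unramified Iwasawa module of the cyclotomic $\Z_p$-extension of $K$ is then infinite, with finite coinvariants. So this extension has a character $\rho_0\ne1$ at which $X/I_T$ has non-zero fibre. On $G_\Phi$, the character $\rho_0$ is neither $1$ nor $\eps$. By the Euler characteristic formulae, $X/I_T$ therefore has a square presentation over the local ring at $\rho_0$, and its determinant is not a unit. Hence $\ch(X/I_T)$ is a proper ideal of $\cO[[\sD]][1/p]$, and Theorem \ref{C} computes it from the $\fp$-adic $L$-functions of $K$.

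\end{document}
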